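\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\OO}{\mathcal O}
\newcommand{\NN}{\mathcal N}
\newcommand{\XX}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\MM}{\mathcal M}
\newcommand{\m}{\mathfrak m}

\begin{document}

\title[Entire curves on hyperk\"ahler varieties]{Trees of rational curves, $p$-adic entire curves, and hyperk\"ahler varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct $p$-adic entire curves by smoothing infinite trees of rational curves in characteristic $p$. In every moduli component of polarized hyperk\"ahler varieties of $K3^{[n]}$ type, and for every large prime $p$, this gives a nonempty $p$-adic open set of members which have Picard number one and contain a Zariski dense entire curve.
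\end{abstract}

\maketitle

\section*{Introduction}

An entire curve in a variety over $\C_p$ is a nonconstant rigid analytic map from the affine line. Such maps are much scarcer than their complex counterparts. Berkovich~\cite{Be} showed that a curve of positive genus receives none, and Cherry~\cite{Ch} proved the same for abelian varieties. Cherry's theorem raises the question whether entire curves are algebraically degenerate in the other varieties with trivial canonical bundle. The question belongs to the non-archimedean theory of hyperbolic and special varieties \cite{JV,MR}. For a general projective hyperk\"ahler variety it has no evident reduction to lower dimension. Such a variety has Picard number one, so it has no Lagrangian fibration and is not birational to a moduli space of sheaves on a surface.

We show that degeneracy fails in every family of polarized deformations of Hilbert schemes of K3 surfaces, whatever the dimension and the polarization (Theorem~\ref{main}). The entire curves start as infinite trees of rational curves in the reduction modulo $p$. No finite branch of the tree lifts to characteristic zero, because its class does not remain algebraic. The whole tree nevertheless lifts, and the failure of its branches to lift forces every node to be smoothed. The generic fibre of the lift is then an affine line.

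\section{Trees of rational curves}

\subsection{The smoothing theorem}
Let $R$ be the ring of integers of $\C_p$, and let $k=\overline{\mathbb F}_p$ be its residue field. Let $\XX$ be a smooth projective $R$-scheme with connected fibres of dimension $d+2$, and let $h$ be an ample line bundle on it. Write $X$ for the generic fibre and $X_0$ for the special fibre.

Call an unramified morphism $f:\PP^1\to X_0$ a \emph{ruled curve} if its normal bundle is $\OO^{d}\oplus\OO(-2)$. The inverse image of the subbundle $\OO^d$ is a field of hyperplanes
\[
H_f\subset f^*T_{X_0}.
\]
Two branches of ruled curves through a point are \emph{transverse} if the tangent line of each lies outside the hyperplane of the other.

A \emph{ruled tree} is a morphism $f:C\to X_0$ with the following properties.
\begin{enumerate}
\item $C$ is a nodal curve, locally of finite type over $k$, whose components $C_v$ are projective lines. Its dual graph is a locally finite tree with exactly one end.
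\item Each $f|_{C_v}$ is a ruled curve, and the two branches at each node are transverse.
\end{enumerate}
Different components may have the same image. A node $x$ divides $C$ into two parts, exactly one of which has finitely many components. We denote that part by $C^x$.

A \emph{sliding} of $f$ is a deformation over $k[[u]]=k[[u_1,\dots,u_r]]$ which keeps all the nodes. It consists of morphisms $\PP^1_{k[[u]]}\to X_0$, one for each component, glued along sections which lift the nodes. Let $L$ be an algebraic closure of the fraction field of $k[[u]]$. The sliding is \emph{dense} if the union of the resulting curves in $X_0\otimes L$ is Zariski dense.

\begin{thm}\label{smooth}
Suppose that $X$ has Picard number one. Let $f:C\to X_0$ be a ruled tree such that
\begin{enumerate}
\item[(i)] some line bundle $\lambda$ on $X_0$ with $\lambda\cdot h^{d+1}=0$ has nonzero degree on every $C^x$;
\item[(ii)] $f$ has a dense sliding.
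\end{enumerate}
Then $X$ contains a Zariski dense entire curve.
\end{thm}

\begin{rem}
(1) Finite trees of rational curves were lifted from characteristic $p$ by Bogomolov, Hassett and Tschinkel~\cite{BHT} and by Li and Liedtke~\cite{LL}, in order to construct rational curves on K3 surfaces. Deformations of ruled divisors on hyperk\"ahler varieties are studied in~\cite{CMP}. In those works the class of the curve must stay algebraic. Condition (i) imposes the opposite on every finite branch.

(2) Over $\C$, Campana and Winkelmann~\cite{CW} obtained dense entire curves in rationally connected manifolds by attaching and smoothing rational curves infinitely often. Their curves are free, whereas each of ours has a nonzero obstruction space.
\end{rem}

For the proof we pass to a noetherian base. The pair $(\XX,h)$ descends to a finitely generated $W(k)$-subalgebra of $R$. Let $A$ be the completion of this algebra at the maximal ideal induced by that of $R$. The inclusion extends to a local homomorphism $A\to R$, and we now regard $\XX$ as a smooth projective $A$-scheme. Put $\Lambda=A[[u]]$, with maximal ideal $\m$.

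\subsection{The normal bundle}
The two tangent lines at a node are distinct, so $f$ is unramified. Since $C$ is a local complete intersection, the cotangent complex of $f$ is $\NN^\vee[1]$ for a vector bundle $\NN$ of rank $d+1$.

\begin{prop}\label{vanish}
$H^1(C,\NN)=0$.
\end{prop}

\begin{proof}
Let $\NN_v$ be the normal bundle of $f|_{C_v}$. We use the usual comparison of $\NN_v$ with $\NN$ (cf.\ \cite[\S2]{GHS}). At a node $x\in C_v\cap C_w$, choose formal coordinates $a,b,c_1,\dots,c_d$ in which $C$ has ideal $(ab,c_1,\dots,c_d)$ and $C_v$ is the $a$-axis. A section of $\NN$ assigns a function on $C$ to each generator of this ideal. The map $\NN_v\to\NN|_{C_v}$ sends $\beta\partial_b+\sum\gamma_i\partial_{c_i}$ to the assignment
\[
ab\mapsto a\beta,\qquad c_i\mapsto\gamma_i .
\]
Its cokernel has length one at $x$. So if $C_v$ contains $e_v$ nodes, then $\deg\NN|_{C_v}=e_v-2$. Moreover, sections of $\NN_v$ and $\NN_w$ glue to a section of $\NN$ whenever they have the same image in
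\[
Q_x=T_{f(x)}X_0/(T_xC_v+T_xC_w).
\]

By transversality, the subbundles $\OO^d\subset\NN_v$ and $\OO^d\subset\NN_w$ both map isomorphically onto $Q_x$ at $x$. These subbundles therefore glue to a subbundle of $\NN$ of rank $d$. It is trivial, because the dual graph is a tree. The quotient is a line bundle of degree $e_v-2$ on $C_v$, and a line bundle on a tree of projective lines is determined by its degrees. We get an exact sequence
\[
0\to\OO_C^{d}\to\NN\to\omega_C\to0 .
\]

The normalization sequence identifies $H^1(C,\OO_C)$ with the cokernel of the difference map $\prod_v k\to\prod_x k$, which is onto for any tree.

Each component has one outgoing node, which leads towards the end, and finitely many incoming nodes. The residue sequence identifies $H^1(C,\omega_C)$ with the cokernel of the map $\prod_xk\to\prod_vk$ which takes, at $v$, the outgoing residue minus the sum of the incoming residues. Given $(s_v)$, put $r_x=\sum_{C_v\subset C^x}s_v$. These sums are finite, and $(r_x)$ maps to $(s_v)$. So this cokernel also vanishes.
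\end{proof}

The obstruction to extending a flat deformation of $C$, together with its map to $\XX$, across a small extension of Artin $A$-algebras with kernel $J$ lies in $H^1(C,\NN)\otimes J$ \cite[Ch.~III, \S2.1]{Il}. This statement does not require $C$ to be quasicompact. Thus deformations extend across all surjections of Artin local $A$-algebras with residue field $k$.

Let $I$ be the kernel of $\Lambda\to k[[u]]$. Suppose that a deformation over $\Lambda/\m^s$ agrees with a given sliding over $\Lambda/(\m^s+I)$. The two glue to a deformation over
\[
\Lambda/\m^s\times_{\Lambda/(\m^s+I)}\Lambda/(\m^{s+1}+I)
\]
\cite[\S3]{Sc}. This ring is a quotient of $\Lambda/\m^{s+1}$, so the deformation extends to $\Lambda/\m^{s+1}$. Induction on $s$ gives

\begin{cor}\label{lift}
Every sliding of $f$ extends to a flat formal curve $\CC$ over $\operatorname{Spf}\Lambda$ with an $A$-morphism to $\XX$.
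\end{cor}

\subsection{The generic fibre}
Apply Corollary~\ref{lift} to a dense sliding. A point $\mathbf u\in(p\Z_p)^r$ extends $A\to R$ to a homomorphism $\Lambda\to R$, and $\m R=\varpi R$ with $0<|\varpi|<1$. Let $\CC_{\mathbf u}$ be the rigid generic fibre of the base change of $\CC$ to $R$. It comes with an analytic map to $X$. The complete local ring of $\CC$ at a node $x$ has the form $\Lambda[[a,b]]/(ab-\epsilon_x)$ with $\epsilon_x\in\m$.

\begin{lem}\label{nodes}
For every $\mathbf u$ and every node $x$, the image of $\epsilon_x$ in $R$ is nonzero. Hence $\CC_{\mathbf u}$ is smooth.
\end{lem}

\begin{proof}
Suppose not, and let $\Lambda'$ be the image of $\Lambda$ in $R$. Over $\Lambda'$ the node persists along a section. Separating the two branches along this section gives a proper flat formal curve with special fibre $C^x$. Since $f^*h$ is ample on $C^x$, Grothendieck's existence theorem makes this curve and its map to $\XX$ algebraic. Thus $f_*[C^x]$ is the specialization of a $1$-cycle $Z$ on $X$.

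By the hard Lefschetz theorem and the theorem on $(1,1)$-classes, the cohomology class of any $1$-cycle on $X$ lies in $h^d\cdot\operatorname{NS}(X)_\Q=\Q\,h^{d+1}$. Cycle classes are compatible with the specialization isomorphism in $l$-adic cohomology, for $l\ne p$. So the degree of $\lambda$ on $C^x$ is a multiple of $\lambda\cdot h^{d+1}=0$. This contradicts (i).
\end{proof}

\begin{lem}\label{line}
$\CC_{\mathbf u}$ is isomorphic to the analytic affine line.
\end{lem}

\begin{proof}
Let $x_0,x_1,\dots$ be the successive nodes on a ray going to the end. The open subsets $V_m=C^{x_m}\setminus\{x_m\}$ increase and cover $C$. Let $\Delta_m\subset\CC_{\mathbf u}$ be the generic fibre of the corresponding open formal subscheme.

The curve $V_m$ is an affine line with finitely many finite trees attached. So $H^1(V_m,\OO)=0$ and $H^0(V_m,\OO)=k[z]$, and $z:V_m\to\A^1$ is proper. By flatness $z$ lifts to a function $z_m$ over $\Lambda$. Modulo $\m^s$ the ring of functions is $(\Lambda/\m^s)[z_m]$, compatibly with base change. Hence $z_m$ is a proper map from $\Delta_m$ to the closed unit disc, and $H^0(\Delta_m,\OO)=\C_p\langle z_m\rangle$. In particular the smooth curve $\Delta_m$ is connected and $z_m$ is nonconstant. It follows that $z_m$ is finite, and then that it is an isomorphism.

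On $V_m$ the reduction of $z_{m+1}$ is constant. Therefore $\Delta_m$ is a disc of radius at most $|\varpi|$ in the coordinate $z_{m+1}$. Fix a point $o\in\Delta_0$. After affine changes of the $z_m$ we have coordinates $w_m$ which vanish at $o$ and have the same differential there. Then
\[
\Delta_m=\{|w_m|\le\rho_m\},\qquad \rho_{m+1}\ge\rho_m/|\varpi| .
\]
Since $w_{m+1}$ is injective on $\Delta_m$, its linear term dominates:
\[
w_{m+1}=w_m+\sum_{j\ge2}b_jw_m^j,\qquad |b_j|\rho_m^{j-1}<1 .
\]
So for $m\ge i$ we have $|w_{m+1}-w_m|<\rho_i^2/\rho_m$ on $\Delta_i$. The $w_m$ thus converge to a function $w$ with $|w-w_i|<\rho_i$ on $\Delta_i$. This function maps $\Delta_i$ isomorphically onto the disc of radius $\rho_i$, and $\rho_i\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{smooth}]
It remains to choose $\mathbf u$. For large $e$ the $A$-module $H^0(\XX,h^e)$ is free, of rank $q$ say, and commutes with base change.

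The $k[[u]]$-points of the smooth locus of the sliding are Zariski dense in each of its components over $L$. Their images are therefore dense in $X_0\otimes L$. Choose $q$ of them on which no nonzero element of $H^0(X_0\otimes L,h^e)$ vanishes, and lift them, by smoothness, to $\Lambda$-points of $\CC$. Evaluation at these points has a determinant $\delta_e\in A[[u]]$ whose image in $k[[u]]$ is nonzero.

The image of $\delta_e$ in $R[[u]]$ is then nonzero, so its zero set in $(p\Z_p)^r$ is closed and nowhere dense. By Baire's theorem there is a point $\mathbf u$ at which no $\delta_e$ vanishes. For this $\mathbf u$ and all large $e$, no nonzero section of $h^e$ on $X$ vanishes on the image of $\CC_{\mathbf u}$. Lemma~\ref{line} completes the proof.
\end{proof}

\section{Entire curves on hyperk\"ahler varieties}

Fix $n\ge2$. A hyperk\"ahler manifold is of \emph{$K3^{[n]}$ type} if it is a deformation of the Hilbert scheme $S^{[n]}$ of a K3 surface $S$. Let $\MM$ be any connected component of the moduli space of polarized manifolds of this type. It has dimension $20$, and its very general member has Picard number one. Using a Hilbert scheme, choose a number field $K\subset\C$ and a smooth polarized family $Y\to B$ over $K$, with $B$ smooth and geometrically connected, whose complex fibres are exactly the members of $\MM$.

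\begin{thm}\label{main}
For every sufficiently large prime $p$ and every embedding $K\to\C_p$, there is a nonempty open subset $\Omega\subset B(\C_p)$ with the following property. For each $b\in\Omega$, the variety $Y_b$ has Picard number one and contains a Zariski dense entire curve.
\end{thm}

We first build a ruled tree on certain birational models of $S^{[n]}$, and then show that such a model occurs in $\MM$.

\subsection{Ruled curves on Hilbert schemes}
Over an algebraically closed field, consider a K3 surface $S$ with the following data.
\begin{enumerate}
\item Two elliptic fibrations $\pi_1,\pi_2:S\to\PP^1$ with different fibre classes.
\item For each $\pi_i$, a zero section $O_i$, a section $P_i$ of infinite order, and an irreducible nodal fibre $F_i$.
\item A point $c\notin F_1\cup F_2$ at which $O_1$ and $O_2$ cross transversally.
\end{enumerate}
Write $\ominus$ for subtraction in a fibre, and $+$ for the union of subschemes. Let $\eta=(y_1,\dots,y_{n-1})$ be a tuple of distinct points of $S$. It gives two kinds of rational curves in $S^{[n]}$.

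If $\Gamma$ is a section or a nodal fibre of $\pi_i$ disjoint from $\eta$, let $\Gamma+\eta$ be the curve $x\mapsto x+\eta$, parametrized by the normalization of $\Gamma$.

If the fibre $E$ of $\pi_i$ through $y_j$ is smooth and contains no other point of $\eta$, let $\Pi_{ij}(\eta)$ be the pencil
\[
x+(y_j\ominus x)+\sum_{l\ne j}y_l\qquad(x\in E),
\]
where the first two terms form a divisor of degree two on $E$.

\begin{lem}\label{ruled}
These are ruled curves, with $d=2n-2$. Branches of $\Gamma+\eta$ and $\Gamma'+\eta$ are transverse wherever the branches of $\Gamma$ and $\Gamma'$ cross transversally. If $\Gamma$ is a section of $\pi_i$, then $\Gamma+\eta'$ and $\Pi_{ij}(\eta)$ are transverse at any common reduced subscheme in which the moving point of $\Gamma$ lies on $E$.
\end{lem}

\begin{proof}
Near reduced subschemes, $S\times S^{n-1}$ is \'etale over $S^{[n]}$. The normalization of $\Gamma$ has normal bundle $\OO(-2)$ in $S$. So $\Gamma+\eta$ is ruled, with hyperplane $T\Gamma\oplus T_\eta S^{n-1}$. This also gives the first assertion on transversality.

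For the pencil we use the \'etale chart $S^{[2]}\times S^{n-2}$. The relative Hilbert square of the smooth fibres of $\pi_i$ is a smooth hypersurface in an open subset of $S^{[2]}$. It is a $\PP^1$-bundle whose fibres are the pencils. Since the canonical bundle of $S^{[n]}$ is trivial, the normal bundle of $\Pi_{ij}(\eta)$ is an extension of $\OO(-2)$ by $\OO^{2n-2}$. Such an extension splits.

At a pair of distinct points of $E$, the hyperplane of the pencil is given by $d\pi_i(v)=d\pi_i(v')$. It does not contain the vector $(v,0)$ with $v\ne0$ tangent to a section. Conversely, the first coordinate of a tangent vector to the pencil is nonzero and tangent to $E$, so it is not tangent to the section.
\end{proof}

\begin{defin}\label{type}
A smooth projective variety $X_0$ is of \emph{elliptic type} if there are a surface $S$ as above, an open subset $U\subset S^{[n]}$, and an open immersion $U\to X_0$, such that
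\begin{enumerate}
\item[(a)] $S^{[n]}\setminus U$ has codimension at least two;
\item[(b)] for general $\eta$, the set $U$ contains all the curves $O_i+\eta$, $P_i+\eta$, $F_i+\eta$ and $\Pi_{ij}(\eta)$.
\end{enumerate}
\end{defin}

\subsection{The tree}

\begin{thm}\label{local}
Let $\XX$ be a smooth projective $R$-scheme whose special fibre is of elliptic type and whose generic fibre $X$ has Picard number one. Then $X$ contains a Zariski dense entire curve.
\end{thm}

\begin{proof}
Let $t_{ij}$ be the automorphism of $S^{n-1}$ which translates the $j$th coordinate by $\ominus P_i$ along $\pi_i$. Choose $\eta\in S^{n-1}(k)$ satisfying the following conditions, each of which holds on a dense open set.
\begin{enumerate}
\item For each $i$, the points $y_j$ lie on distinct smooth fibres of $\pi_i$, none of which contains $c$. On the fibre through $y_j$ we have $P_i\ne O_i$ and $y_j\notin\{O_i,P_i,2P_i\}$.
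\item The curves in Definition~\ref{type}(b) are defined and lie in $U$, both for $\eta$ and for each $t_{ij}\eta$.
\item The set $\Sigma$ of points $x\in S$ with $x\in\eta$ or $x+\eta\notin U$ is finite.
\end{enumerate}
The smooth $k$-points of any fibre form a torsion group. So there is an $N\ge1$ such that $NP_i$ and $O_i$ agree over $\pi_i(\Sigma)$ for $i=1,2$. Then $t_{ij}^N\eta=\eta$. Also each section $mNP_i$ avoids $\Sigma$, because $O_i$ does. Hence $mNP_i+\eta$ is a ruled curve in $U$ for all $m\ge1$.

Let $k[[u]]$ be the complete local ring of $S^{n-1}$ at $\eta$, and let $\tilde\eta$ be the tautological point. We describe the sliding directly. The tree is its reduction at $u=0$.

\emph{Loops.} Let $\zeta$ be a $k[[u]]$-point of $S^{n-1}$ reducing to $\eta$. For a triple $(i,j,m)$ with $m\ge1$, put $\zeta'=t_{ij}\zeta$ and $\zeta''=t_{ij}^{mN}\zeta$. The \emph{loop} of type $(i,j,m)$ from $\zeta$ to $\zeta''$ is the chain of ten curves
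\begin{gather*}
O_i+\zeta,\quad \Pi_{ij}(\zeta),\quad P_i+\zeta',\quad F_i+\zeta',\quad F_i+\zeta',\\
P_i+\zeta',\quad \Pi_{ij}(\zeta),\quad mNP_i+\zeta'',\quad F_i+\zeta'',\quad F_i+\zeta'' .
\end{gather*}
A section is glued to a pencil where its moving point lies on the fibre through $\zeta_j$. The three members of the pencil used in this way are
\[
O_i+\zeta_j,\qquad P_i+(\zeta_j\ominus P_i),\qquad mNP_i+(\zeta_j\ominus mNP_i).
\]
A section is glued to a copy of $F_i$ at their intersection, which is a smooth point of $F_i$. Two consecutive copies of $F_i$ are glued along opposite branches of the node.

At $u=0$ the first and third of the displayed members coincide. By (1) they differ from the second, and all three are reduced. So the two gluing points on each inner component are distinct. By Lemma~\ref{ruled} all the junctions are transverse. Note that $\zeta''$ again reduces to $\eta$.

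\emph{Branches.} Take a finite word of triples whose last letter has the form $(1,1,m)$. Starting from $F_1+\tilde\eta$, attach the corresponding loops one after another, as follows. From a curve $F_i+\zeta$, pass to $O_i+\zeta$ at the point $O_i\cap F_i$. If the next loop has first index $i$, this is its first curve. Otherwise pass on through $c$ to $O_{3-i}+\zeta$, which is its first curve. Since $c$ lies neither on $F_1\cup F_2$ nor on a fibre through a point of $\eta$, the gluing points on each component are again distinct.

The last loop ends with a copy of $F_1+\zeta$. Append $e$ further copies of this curve, glued along opposite branches of the node, with $e$ to be chosen below. The resulting finite chain, without the initial $F_1+\tilde\eta$, is the \emph{branch} of the word.

Enumerate the words. Form a half-infinite chain of copies of $F_1+\tilde\eta$, glued along opposite branches of the node, and attach the $s$th branch to the $s$th copy. At $u=0$ this is a ruled tree $f:C\to U\subset X_0$, and we have constructed a sliding of it.

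\emph{Condition (i).} Choose a smooth fibre of $\pi_1$ disjoint from $\eta$. Let $D$ be the closure in $X_0$ of the set of subschemes in $U$ which meet this fibre. It is a nonzero effective divisor disjoint from $F_1+\eta$. Put
\[
\lambda=(D\cdot h^{2n-1})\,h-(h^{2n})\,D .
\]
Then $\lambda\cdot h^{2n-1}=0$, and $\lambda$ has positive degree on $F_1+\eta$. For each branch take $e$ so large that $\lambda$ has positive degree on every terminal segment of the branch. Every $C^x$ is either such a segment, or a finite union of whole branches and copies of $F_1+\eta$. So $\lambda$ has positive degree on it.

\emph{Condition (ii).} Let $y\in S(L)$ lie over the generic point of $S$. Its orbit under translation by $\ominus NP_1$ is an infinite subset of a smooth fibre of $\pi_1$, so it meets infinitely many fibres of $\pi_2$. Each point of this orbit again lies over the generic point of $S$, so its orbit under translation by $\ominus NP_2$ is dense in its fibre of $\pi_2$. Thus the monoid generated by the two translations has a dense orbit through $y$.

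Apply this in each coordinate. If $G$ is the monoid generated by the $t_{ij}^N$, then $G\tilde\eta$ is dense in $S^{n-1}\otimes L$. The sliding contains the curve
\[
mNP_1+t_{11}^{mN}g\tilde\eta
\]
for every $g\in G$ and $m\ge1$. For fixed $m$ these curves are dense in the divisor of subschemes which meet $mNP_1$. The sections $mNP_1$ are distinct, so the sliding is dense. Theorem~\ref{smooth} now applies.
\end{proof}

\begin{rem}
Translations along elliptic fibrations are a familiar source of dense sets of points on K3 surfaces; see \cite{BT}. Here the pencils let a connected curve carry out these translations on each of the $n-1$ resting points separately.
\end{rem}

\subsection{Members of maximal Picard number}

\begin{prop}\label{exists}
The component $\MM$ contains a complex variety of elliptic type.
\end{prop}

\begin{proof}
Let $\HH$ denote the hyperbolic plane. We use two facts.

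First, an even indefinite lattice has an orthogonal summand $\HH$ if its rank exceeds the number of generators of its discriminant group by at least three \cite[Corollary~1.13.5]{Ni}.

Second, for a manifold of $K3^{[n]}$ type, $H=H^2(-,\Z)$ is the orthogonal complement of a primitive vector $v$, with $v^2=2n-2$, in Markman's even unimodular lattice $\tilde H$ of signature $(4,20)$. This embedding is locally constant in families \cite[\S9]{Ma}. A projective such manifold is birational to $S^{[n]}$ for some K3 surface $S$ if there is a $w\in\tilde H$, orthogonal to the transcendental lattice, with $w^2=0$ and $v\cdot w=-1$ \cite[Proposition~5]{Ad}.

\emph{The period.} Start with any member of $\MM$, with polarization $h$. The lattice $h^\perp\subset H$ has signature $(2,20)$, and its discriminant group has at most two generators. So it contains $\HH^2$. Choose a primitive sublattice $T_0\subset\HH^2$ with Gram matrix $\operatorname{diag}(4,4)$. Then $T_0\oplus\Z v$ is primitive in $\tilde H$.

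By weak approximation on the Grassmannian, there is a primitive sublattice $T\subset h^\perp$ of rank two which is close to the period plane over $\mathbb R$, and close to $T_0$ at each prime dividing $2n-2$. By the local Torelli theorem, $T$ is the transcendental lattice of a nearby member $X_0$ of $\MM$.

The lattice $T\oplus\Z v$ is primitive in $\tilde H$. At primes dividing $2n-2$ this follows from the approximation, and at other primes $\Z v$ is an orthogonal summand of $\tilde H$. By unimodularity there is a $w\in T^\perp$ with $v\cdot w=-1$. The lattice $T^\perp\cap H$ has signature $(1,20)$, and its discriminant group has at most three generators, so it contains a copy of $\HH$. Changing the component of $w$ in this copy, we arrange that $w^2=0$. Thus $X_0$ is birational to $S^{[n]}$, where $S$ has transcendental lattice $T$.

Since $T\otimes\Z_2\simeq T_0\otimes\Z_2$, the lattice $T$ has no vector of norm $2$. Its determinant is a square in $\Q_2$ while $3$ is not, so it has no isometry of order three.

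\emph{The fibrations.} Take the root lattices to be negative definite. By \cite[\S1.13]{Ni},
\[
\operatorname{NS}(S)\simeq\HH\oplus E_8^{2}\oplus T(-1)\simeq\HH\oplus D_{16}^+\oplus T(-1).
\]
A decomposition $\operatorname{NS}(S)=\HH\oplus W$ gives an elliptic fibration with a section. Its reducible fibres are described by the roots of $W$, and its Mordell--Weil rank is the corank of the root lattice \cite{SS}. As $T$ has no roots, we get two different fibrations $\pi_1$ and $\pi'$, both of Mordell--Weil rank two. The first is the fibration of Shioda and Inose~\cite{SI}. It has two fibres of type $II^*$, and its other fibres are irreducible.

If $\pi_1$ had no nodal fibre, its $j$-invariant would have no pole, and the fibres $II^*$ would force $j=0$. Complex multiplication in the fibres would then give an isometry of $T$ of order three. So $\pi_1$ has a nodal fibre.

Let $g$ be a translation of infinite order along $\pi'$. It does not fix the fibre class of $\pi_1$. Otherwise it would fix the sum of the two fibre classes, which is big and nef, and so would have finite order. Put $\pi_2=\pi_1\circ g$. Choose $O_i,P_i,F_i$, taking for $O_2$ one of the infinitely many sections of $\pi_2$ not contained in a fibre of $\pi_1$.

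\emph{The crossing.} Choose a small disc in $O_2\setminus F_2$ which is a local section $s$ of $\pi_1$ over smooth fibres. Let $\beta_P$ and $\beta_s$ be the Betti coordinates of $P_1$ and $s$, with values in $\mathbb R^2$. The fibration is not isotrivial and $P_1$ is not torsion. By Manin's theorem of the kernel, $\beta_P$ has rank two at a general point (see \cite{CMZ}).

On a smaller disc, and for large $m$, the map $\beta_P-\beta_s/m$ is therefore a local diffeomorphism whose image contains a ball independent of $m$. It takes a value in $\frac1m\Z^2$, and at such a point $mP_1$ crosses $O_2$ transversally. Replacing $O_1$ and $P_1$ by $mP_1$ and $(m+1)P_1$, we obtain the point $c$.

\emph{The open set.} Let $U$ be the domain of definition of the birational map $S^{[n]}\dashrightarrow X_0$. Both canonical bundles are trivial, so the map is an open immersion on $U$ and an isomorphism in codimension one. This gives condition (a).

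Each family of curves in (b) is a $\PP^1$-bundle over an open subset of $S^{n-1}$, immersed in $S^{[n]}$ as a hypersurface. The symplectic form $\sigma$ has rank $2n-2$ on this bundle and is pulled back from its base. Suppose that the general curve of the family met $S^{[n]}\setminus U$. Then this set would have a component $Z$ of dimension $2n-2$ on which $\sigma$ is generically nondegenerate.

We exclude this by a standard argument (cf.\ \cite{Hu}). Let $a$ and $b$ be the projections from the normalized graph of the birational map to $S^{[n]}$ and $X_0$. By purity of the exceptional locus there is a prime divisor $\mathcal E$ with $a(\mathcal E)=Z$, and $b$ contracts $\mathcal E$ as well. At a general point of $\mathcal E$, the kernel of $a^*\sigma|_{\mathcal E}$ is the line $\ker(da|_{\mathcal E})$. The same form is pulled back by $b$, so this line contains the nonzero space $\ker(db|_{\mathcal E})$. This is impossible, because $(a,b)$ is finite. Hence (b) holds.
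\end{proof}

\subsection{Reduction modulo $p$}
We use the following theorem of Maulik and Poonen, which is proved by crystalline methods \cite[Theorem~1.7]{MP}. Let $\mathcal B$ be an irreducible separated $R$-scheme of finite type carrying a smooth proper family. Then the points of $\mathcal B(R)$ where the Picard number in characteristic zero exceeds that of the geometric generic fibre form a nowhere dense set.

\begin{proof}[Proof of Theorem~\ref{main}]
Extend $Y\to B$ to a smooth projective family over a scheme $\mathcal B$, which is separated and smooth, with geometrically connected fibres, over a localization $\OO_K[1/M]$. By Proposition~\ref{exists}, some complex point of $\mathcal B$ has a fibre of elliptic type. This point, and the finitely many data in Definition~\ref{type}, are defined over a finitely generated $\OO_K[1/M]$-algebra $A_0\subset\C$.

After localizing $A_0$, all the geometric fibres over $A_0$ are of elliptic type. The only condition needing comment is that $P_i$ has infinite order. Translation by $P_i$ extends to an automorphism over $A_0$. It has infinite order on the second cohomology of the complex K3 surface, and hence on that of every fibre.

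For large $p$ and any embedding $K\to\C_p$, there is an $\OO_K$-algebra homomorphism $A_0\to k$. It gives a point of $\mathcal B(k)$ whose fibre is of elliptic type. The points of $\mathcal B(R)$ reducing to it form an open polydisc. By the theorem of Maulik and Poonen, the fibres have Picard number one over a dense open subset $\Omega$ of this polydisc. Theorem~\ref{local} applies to each of them.
\end{proof}

Algebraic points are dense in $\Omega$, and $\Omega$ is Zariski dense in $B$. The varieties of lines on smooth cubic fourfolds fill a dense open subset of one component $\MM$, with $n=2$ \cite{BD}. This gives

\begin{cor}
Let $p$ be sufficiently large in terms of $\MM$, and fix an embedding $\overline\Q\to\C_p$. The members of $\MM$ which are defined over $\overline\Q$, have Picard number one, and contain a Zariski dense entire curve over $\C_p$ are Zariski dense in $\MM$. In particular, for every large $p$ there are cubic fourfolds over $\overline\Q$ whose varieties of lines have these properties.
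\end{cor}

\begin{rem}
The construction needs a reduction of elliptic type. It does not decide whether every member of $\MM$ contains a Zariski dense entire curve, and we have not treated the other deformation types.
\end{rem}

\end{document}
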